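\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\Hh}{\dot H^{1/2}}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The cubic hyperbolic NLS on $\R^3$]{Scattering or divergence of the critical norm for the cubic hyperbolic Schr\"odinger equation on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study large solutions of the cubic hyperbolic Schr\"odinger equation on $\R^3$, for both signs of the nonlinearity and without symmetry. We prove that every solution with data in the critical space $\Hh$ either scatters or has critical norm tending to infinity at the end of its lifespan. For smooth localized data, the divergence is at least as fast as a power of a logarithm. We also bound the scattering norm by the exponential of a power of the supremum of the critical norm. The main tools are a smoothing estimate on null planes which sees the solution at only two times, a localized interaction Morawetz estimate, and the backward propagation of concentration.
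\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the cubic hyperbolic (or non-elliptic) Schr\"odinger equation
\begin{equation}\label{nls}
\begin{aligned}
(i\partial_t+\cL)u&=\mu F(u),\qquad F(u)=|u|^2u,\\
u(0)&=u_0\in \Hh(\R^3),
\end{aligned}
\end{equation}
where $\cL=\partial_1^2+\partial_2^2-\partial_3^2$, $\mu=\pm1$, and $u$ is complex-valued. For $\mu=-1$ it models a light pulse in a Kerr medium with normal group velocity dispersion \cite{Fi,SS}. We ask how solutions with large data behave.

Regular solutions of \eqref{nls} conserve three quantities:
\begin{enumerate}
\item Energy: $\int \frac12\big(|\partial_1u|^2+|\partial_2u|^2-|\partial_3u|^2\big)+\frac\mu4|u|^4\,dx$.
\item Mass: $\int|u|^2dx$.
\item Momentum: $\im\int\bar u\nabla u\,dx$.
\end{enumerate}
The energy is indefinite and controls no derivative. The scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$ preserves the equation and the $\Hh$ norm. We write $[0,T_+)$ for the maximal forward lifespan. We say that $u$ \emph{scatters} if $T_+=\infty$ and $e^{-it\cL}u(t)$ converges in $\Hh$ as $t\to\infty$.

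Equation \eqref{nls} belongs to the family
\begin{equation}\label{gen}
\Big(i\partial_t+\sum_{j\le k}\partial_j^2-\sum_{j>k}\partial_j^2\Big)u=\mu|u|^\alpha u,\qquad x\in\R^d,\quad 1\le k<d.
\end{equation}
Ghidaglia and Saut developed the Cauchy theory for such equations \cite{GS1} and ruled out localized travelling waves \cite{GS2}. The local and small data theories are the same as for the Laplacian. Little is known for large data; see the survey \cite{SW}. For \eqref{nls}, variance identities and numerical work on pulse splitting are discussed in \cite{BKR,Fi,SS}. For the planar cubic equation, a profile decomposition was obtained in \cite{DMPS}.

\medskip
\noindent\textbf{The critical norm problem.} Can a solution fail to scatter while its critical norm stays bounded? If $\cL$ is replaced by $\Delta$, the answer depends on the sign. For $\mu=1$, Kenig and Merle \cite{KM} proved that it cannot; see \cite{Mu} for higher dimensions. For $\mu=-1$ it can, because of solitary waves. In that case Merle and Rapha\"el \cite{MR} proved that the critical norm of a radial $H^1$ solution which blows up in finite time diverges at least like a power of $|\log(T_+-t)|$. To our knowledge, no result of either type was known for \eqref{nls}. The Morawetz inequality used in \cite{KM} and the energy estimates used in \cite{MR} both rely on ellipticity.

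Our main result settles the problem for \eqref{nls}, with a full limit in place of the limit superior of \cite{KM}.

\begin{theorem}\label{main}
Let $\mu=\pm1$ and $u_0\in\Hh(\R^3)$. Either the solution of \eqref{nls} scatters, or
\[
\lim_{t\uparrow T_+}\|u(t)\|_{\Hh}=\infty .
\]
\end{theorem}

Under mild assumptions on the data, the divergence comes with a rate.

\begin{theorem}\label{rate}
Suppose that the solution of \eqref{nls} does not scatter, and let $\gamma=1/600$.

\noindent (1) If $T_+<\infty$ and $u_0\in\dot H^s$ for some $s>\frac12$, then $\|u(t)\|_{\Hh}\ge|\log(T_+-t)|^\gamma$ for all $t$ close to $T_+$.

\noindent (2) If $T_+=\infty$ and $u_0\in L^1$, then $\|u(t)\|_{\Hh}\ge(\log t)^\gamma$ for all large $t$.
\end{theorem}

The scattering alternative is also quantitative.

\begin{theorem}\label{bound}
There is an absolute constant $C$ with the following property. If $u$ solves \eqref{nls} on an interval $I$, $E\ge1$ and $\sup_{I}\|u(t)\|_{\Hh}<E$, then
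\[
\|u\|_{L^5(I\times\R^3)}\le\exp(CE^{560}).
\]
\end{theorem}

\noindent\emph{Remark.} The exponents are not optimized. We do not decide whether non-scattering solutions of \eqref{nls} exist. In Section 8 we prove a weaker statement, above the critical regularity, for \eqref{gen} with any mass-supercritical polynomial nonlinearity. The planar cubic equation is mass-critical and is not covered.

\medskip
\noindent\textbf{The method.} The normal $n$ of a null plane satisfies $n_1^2+n_2^2=n_3^2$. For one component of the momentum, the flux through such a plane is nonnegative and contains no nonlinear term. This is a local form of a cancellation known from the variance identity of the planar equation \cite{GS2,SS}. It gives a smoothing estimate of the type known for linear equations \cite{KPV}, with a constant depending only on the critical norms at the two ends of the time interval. We use it to localize an interaction Morawetz estimate. Such estimates go back to \cite{CKSTT}, and we use the version on hyperplanes due to Planchon and Vega \cite{PV}; see also \cite{CGT}.

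We then trace each concentration of the solution backward in time until we meet a concentration of the free wave $e^{it\cL}u_0$. The idea of such chains is taken from Tao's work on the Navier--Stokes equations \cite{T2}. The Morawetz estimate shows that a chain of length $\ell$ is accompanied by mass of order $\ell$ in a ball of radius of order $\ell$. As in the arguments of Bourgain \cite{Bo} and Tao \cite{T1}, local mass conservation and Hardy's inequality allow this only on a bounded number of scales.

\medskip
\noindent\textbf{Plan of the paper.} Section 2 fixes the notation. Section 3 contains the smoothing and Morawetz estimates, and Section 4 the local theory. Single concentrations are studied in Section 5 and chains of them in Section 6. Theorems \ref{main}--\ref{bound} are proved in Section 7. Section 8 treats equation \eqref{gen}.

\section{Notations and function spaces}

Unless indicated otherwise, the constants in $\lesssim$ are absolute. The ball of center $x$ and radius $R$ is $B(x,R)$, and $\mathbf M$ is the Hardy--Littlewood maximal operator in $x$. Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$, and put $\chi_{x,R}=\chi((\cdot-x)/R)$. For $N\in2^{\mathbb Z}$, let $P_{\le N}$ be the Fourier multiplier $\chi(\xi/N)$, and let $P_N=P_{\le N}-P_{\le N/2}$.

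\medskip
\noindent\textbf{Function spaces.} We use the embedding $\Hh\subset L^3$, the Bernstein inequalities
\begin{equation}\label{bern}
\|P_Nf\|_{L^\infty}\lesssim N\|f\|_{\Hh},\qquad \|P_Nf\|_{L^5}\lesssim N^{2/5}\|f\|_{\Hh},
\end{equation}
and Hardy's inequality
\begin{equation}\label{hardy}
\int_0^\infty\|f\|_{L^2(B(x_0,r))}^2\frac{dr}{r^2}=\int\frac{|f(x)|^2}{|x-x_0|}dx\lesssim\|f\|_{\Hh}^2 .
\end{equation}
Multiplication by $\chi_{x,R}$ is bounded on $L^2$ and on $\dot H^1$, hence on $\Hh$, uniformly in $x$ and $R$. For a time interval $J$ we set
\[
\|u\|_{S(J)}=\|u\|_{L^5(J\times\R^3)},\qquad \|u\|_{W(J)}=\||\nabla|^{1/2}u\|_{L^{10/3}(J\times\R^3)} .
\]
A solution is called \emph{smooth} if it is continuous in time with values in $H^k$ for every $k$.

\medskip
\noindent\textbf{Null coordinates.} For an angle $\vartheta$, the vectors
\[
n=\tfrac1{\sqrt2}(\cos\vartheta,\sin\vartheta,1),\qquad e=\tfrac1{\sqrt2}(\cos\vartheta,\sin\vartheta,-1),\qquad e'=(-\sin\vartheta,\cos\vartheta,0)
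\]
are orthonormal. Writing $x=\sigma n+ye+ze'$, we have $\cL=2\partial_\sigma\partial_y+\partial_z^2$. We take $\vartheta=0$ except in the proof of Theorem \ref{smoothing}.

\medskip
\noindent\textbf{The small parameter.} Given $E\ge1$, we let
\begin{equation}\label{eps}
\ep=\text{the largest element of $2^{\mathbb Z}$ not exceeding } c_0E^{-10}.
\end{equation}
Here $c_0>0$ is a sufficiently small absolute constant. The implicit constants in Sections 3--6 do not depend on it. In particular, $E^2\ep^{1/5}$ is as small as we wish.

\section{Global smoothing and Morawetz estimates}

In this section we assume:
\begin{equation}\label{H}
u\text{ is a smooth solution on }I=[0,T],\qquad E\ge1,\qquad \|u(0)\|_{\Hh}<E,\quad\|u(T)\|_{\Hh}<E .
\end{equation}
No bound is assumed at intermediate times.

Let $\rho=|u|^2$ and $q=\im(\bar uu_y)$. In null coordinates, the equation gives
\begin{align}
\rho_t&=-2\partial_\sigma q-2\partial_y\im(\bar uu_\sigma)-2\partial_z\im(\bar uu_z),\label{law1}\\
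q_t&=-2\partial_\sigma|u_y|^2-2\partial_z\re(\bar u_zu_y)-\partial_y\Big(2\re(\bar u_\sigma u_y)+\frac\mu2\rho^2-\frac12\cL\rho\Big).\label{law2}
\end{align}
For the second identity, write $q_t=2\im(\bar u_tu_y)+\partial_y\im(\bar uu_t)$ and substitute for $u_t$. By Plancherel's theorem in $y$, every $f\in H^1$ satisfies
\begin{equation}\label{mom}
\int\Big|\iint\im(\bar ff_y)\,dy\,dz\Big|\,d\sigma\le\||\partial_y|^{1/2}f\|_{L^2}^2\le\|f\|_{\Hh}^2 .
\end{equation}

\begin{theorem}[Smoothing Estimate]\label{smoothing}
For all $x_0\in\R^3$ and $R>0$,
\begin{equation}\label{A}
\int_I\int_{B(x_0,R)}|\nabla u|^2\,dx\,dt\lesssim E^2R .
\end{equation}
\end{theorem}

\begin{proof}
Integrate \eqref{law2} over the half-space $\{\sigma>c\}$. The derivatives in $y$ and $z$ disappear, and
\[
\frac d{dt}\int_{\sigma>c}q\,dx=2\iint_{\sigma=c}|u_y|^2\,dy\,dz .
\]
By \eqref{mom} at the times $0$ and $T$, we get $\int_I\iint_{\sigma=c}|u_y|^2\le E^2$ for every $c$. Integrating in $c$ gives \eqref{A} with $e\cdot\nabla u$ in place of $\nabla u$. The vectors $e$ corresponding to $\vartheta=0,\frac\pi2,\pi$ form a basis of $\R^3$.
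\end{proof}

\begin{lemma}\label{conseq}
Let $t,t'\in I$, $x\in\R^3$, $R>0$ and $N\in2^{\mathbb Z}$, and let $J\subset I$ be an interval with $|J|\le R^2$. Then
\begin{align}
\big|\|\chi_{x,R}u(t)\|_{L^2}-\|\chi_{x,R}u(t')\|_{L^2}\big|&\lesssim E\,(|t-t'|/R)^{1/2},\label{B}\\
\|u(t)\|_{L^2(B(x,R))}&\lesssim ER^{1/2},\label{Mo}\\
\|u\|_{L^4(J\times B(x,R))}^2&\lesssim E^2R^{1/2},\label{L4}\\
\|P_{\le N}u(t)\|_{L^\infty}\lesssim EN,\qquad\|P_Nu\|_{L^2(I\times B(x,R))}&\lesssim ER^{1/2}N^{-1}.\label{LP}
\end{align}
The estimates \eqref{Mo} and \eqref{L4} also hold for $P_{\le N}u$.
\end{lemma}

\begin{proof}
By \eqref{law1},
\[
\Big|\frac d{dt}\|\chi_{x,R}u\|_{L^2}^2\Big|\lesssim R^{-1}\|\chi_{x,R}u\|_{L^2}\|\nabla u\|_{L^2(B(x,2R))}.
\]
So \eqref{B} follows from \eqref{A} and the Cauchy--Schwarz inequality in time.

For \eqref{Mo}, let $\Lambda=\sup_{t,x,R}R^{-1/2}\|u(t)\|_{L^2(B(x,R))}$. It is finite because $u\in C(I;L^3)$. If $R^2\ge T$, then \eqref{Mo} follows from \eqref{B} with $t'=0$ and H\"older's inequality. If $R^2<T$, fix $K\ge2$. By \eqref{A} there is $t'\in I$ with $|t-t'|\le R^2$ and
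\[
\|\nabla u(t')\|^2_{L^2(B(x,KR))}\lesssim E^2K/R .
\]
The mean of $u(t')$ over $B(x,KR)$ is $O(\Lambda/(KR))$. Poincar\'e's inequality on this ball and \eqref{B} give
\[
\|u(t)\|_{L^2(B(x,R))}\lesssim\|u(t')\|_{L^2(B(x,2R))}+ER^{1/2}\lesssim\big(K^{3/2}E+K^{-1}\Lambda\big)R^{1/2}.
\]
Taking $K$ to be a large absolute constant, we obtain $\Lambda\lesssim E$.

For \eqref{L4} we use Hedberg's argument \cite{He}. Let $v=\chi_{x,R}u(t)$. Comparing $v$ with its averages over balls of radius $r$ and using \eqref{Mo}, we find $|v|\lesssim E/r+r\,\mathbf M(\nabla v)$ for every $r>0$. Hence $|v|^2\lesssim E\,\mathbf M(\nabla v)$, and
\[
\|v\|_{L^4}^4\lesssim E^2\|\nabla v\|_{L^2}^2\lesssim E^2\big(\|\nabla u(t)\|_{L^2(B(x,2R))}^2+E^2/R\big).
\]
Now integrate over $J$ and use \eqref{A}.

The first bound in \eqref{LP} follows from \eqref{Mo}, by splitting the kernel of $P_{\le N}$ into dyadic shells. The estimates \eqref{A}, \eqref{Mo} and \eqref{L4} are uniform in the center of the ball, so they are preserved by convolution with integrable functions of $x$. This gives the last assertion. It also gives the second bound in \eqref{LP}, since $P_Nu=N^{-1}k_N*\nabla u$ with $\|k_N\|_{L^1}\lesssim1$.
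\end{proof}

For a ball $B$, define
\[
\cB_B(t)=\int_\R\Big(\iint1_B\,|u|^2\,dy\,dz\Big)\Big(\iint1_B\,\big|\partial_y|u|\big|^2\,dy\,dz\Big)\,d\sigma .
\]
The next estimate bounds this quantity by the mass that is actually present near $B$.

\begin{theorem}[Localized Interaction Morawetz Estimate]\label{moraw}
Let $J\subset I$ be a compact interval with $|J|\le R^2$, and let $J'=\{t\in I:\operatorname{dist}(t,J)\le R^2\}$. Then
\[
\int_J\cB_{B(x_0,R)}(t)\,dt\lesssim E^4m,\qquad m=\max_{t\in J'}\|u(t)\|_{L^2(B(x_0,2R))}^2 .
\]
\end{theorem}

\begin{proof}
Put $\phi=\chi_{x_0,R}^2$ and $B'=B(x_0,2R)$. Define functions of $(t,\sigma)$ by
\[
\mathsf r=\iint\phi\rho\,dy\,dz,\qquad\mathsf q=\iint\phi q\,dy\,dz,\qquad\mathsf k=\iint\phi|u_y|^2\,dy\,dz .
\]
From \eqref{law1} and \eqref{law2} we get $\mathsf r_t+2\mathsf q_\sigma=f_1$ and $\mathsf q_t+2\mathsf k_\sigma=f_2$, where
\[
\|f_1\|_{L^1_\sigma}\lesssim\frac1R\int_{B'}|u||\nabla u|,\qquad
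\|f_2\|_{L^1_\sigma}\lesssim\frac1R\int_{B'}\big(|\nabla u|^2+|u|^4+R^{-2}|u|^2\big).
\]
For the last term of \eqref{law2} we have used $\iint\phi\,\partial_y\cL\rho=\iint(2\phi_{yy}\rho_\sigma+\phi_{yz}\rho_z)$. The action
\[
\mathcal A(t)=\iint\operatorname{sgn}(\sigma-\sigma')\,\mathsf q(t,\sigma)\,\mathsf r(t,\sigma')\,d\sigma\,d\sigma'
\]
therefore satisfies
\begin{equation}\label{action}
\mathcal A'(t)=4\int(\mathsf k\mathsf r-\mathsf q^2)\,d\sigma+O\big(\|f_2\|_{L^1}\|\mathsf r\|_{L^1}+\|f_1\|_{L^1}\|\mathsf q\|_{L^1}\big).
\end{equation}
Where $u\ne0$ we have $|u_y|^2=|\partial_y|u||^2+q^2/\rho$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{pos}
\mathsf k\mathsf r-\mathsf q^2\ge\mathsf r\iint\phi\,\big|\partial_y|u|\big|^2\,dy\,dz .
\end{equation}
So the main term in \eqref{action} is at least $4\cB_{B(x_0,R)}(t)\geq0$.

On $J'$ we have $\|\mathsf r\|_{L^1}\le m$ and $\|\mathsf q\|_{L^1}+R\|f_1\|_{L^1}\lesssim m^{1/2}\|\nabla u\|_{L^2(B')}$. Since $|J'|\le3R^2$, the estimates \eqref{A}, \eqref{Mo} and \eqref{L4} show that the error in \eqref{action} has integral $O(E^4m)$ over $J'$.

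It remains to find $t_1\le\min J$ and $t_2\ge\max J$ in $J'$ with $|\mathcal A(t_i)|\lesssim E^2m$. We treat $t_1$; the choice of $t_2$ is symmetric. If $0\in J'$, take $t_1=0$ and apply \eqref{mom} to $\chi_{x_0,R}u(0)$. Otherwise $J'$ contains an interval of length $R^2$ to the left of $J$. By \eqref{A}, this interval contains a time $t_1$ with $\|\nabla u(t_1)\|_{L^2(B')}\lesssim ER^{-1/2}$. Then $|\mathcal A(t_1)|\lesssim m^{3/2}ER^{-1/2}\lesssim E^2m$ by \eqref{Mo}. Integrating \eqref{action} over $[t_1,t_2]$ completes the proof.
\end{proof}

\section{Local well-posedness and a scattering criterion}

The kernel of $e^{it\cL}$ has modulus $(4\pi|t|)^{-3/2}$, so the usual Strichartz estimates hold \cite{GS1,KT}. Together with the fractional Leibniz rule and Sobolev embedding they give, for a solution on $J\ni t_0$,
\begin{equation}\label{str}
\begin{aligned}
\|u\|_{W(J)}&\le C\|u(t_0)\|_{\Hh}+C\|u\|_{S(J)}^2\|u\|_{W(J)},\\
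\|u\|_{S(J)}&\le\|e^{i(t-t_0)\cL}u(t_0)\|_{S(J)}+C\|u\|_{S(J)}^2\|u\|_{W(J)} .
\end{aligned}
\end{equation}
The following statement is the standard critical local theory \cite{CW}, \cite[Section 2]{KM}. Its proof uses the linear group only through the Strichartz estimates, so it applies to $\cL$ without change.

\begin{theorem}[Local Well-posedness]\label{lwp}
For $u_0\in\Hh$ there is a unique maximal solution $u\in C([0,T_+);\Hh)$ of \eqref{nls} whose $S$ and $W$ norms are finite on compact subintervals. If $\|u\|_{S([0,T_+))}<\infty$, then $u$ scatters. If $T<T_+$, then $u$ is a limit in $C([0,T];\Hh)$ of smooth solutions on $[0,T]$.
\end{theorem}

We also need a refined Sobolev inequality. If $|g_N|\le\min(2\ep N,|P_Nv|)$ on $J\times\R^3$ for all $N$, then
\begin{equation}\label{ref}
\Big\|\sum_Ng_N\Big\|_{S(J)}\lesssim\ep^{1/3}\|v\|_{W(J)}^{2/3}.
\end{equation}
Indeed, $|P_Nv|\lesssim N^{-1/2}\mathbf M(|\nabla|^{1/2}v)$, so $\sum_N|g_N|\lesssim\ep^{1/3}\mathbf M(|\nabla|^{1/2}v)^{2/3}$.

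\begin{lemma}\label{crit}
Suppose that $u$ does not scatter, $0\le T<T_+$ and $\|u(T)\|_{\Hh}<E$. Then there are $t\ge T$, $x\in\R^3$ and $N\in2^{\mathbb Z}$ such that
\[
|P_Ne^{i(t-T)\cL}u(T)(x)|\ge2\ep N,\qquad N\ge\ep\,(T_+-T)^{-1/2}.
\]
The second condition is empty when $T_+=\infty$.
\end{lemma}

\begin{proof}
Suppose not, and let $v=e^{i(t-T)\cL}u(T)$ and $J=[T,T_+)$. By \eqref{bern}, the frequencies $N<\ep|J|^{-1/2}$ contribute $O(E\ep^{2/5})$ to $\|v\|_{S(J)}$. By \eqref{ref}, the others contribute $O(\ep^{1/3}E^{2/3})$. Thus $\|v\|_{S(J)}\lesssim c_0^{1/3}/E$. A continuity argument based on \eqref{str} now gives $\|u\|_{W(J)}\lesssim E$ and $\|u\|_{S(J)}\lesssim c_0^{1/3}/E$. So $u$ scatters, a contradiction.
\end{proof}

\section{Nonlinear Analysis of the Bubbles}

We assume \eqref{H} again. Let $\tilde u(t)=u(t)$ for $t\in I$, and $\tilde u(t)=e^{i(t-T)\cL}u(T)$ for $t>T$.

\begin{definition}
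A \emph{bubble} is a triple $\fb=(t,x,N)\in[0,\infty)\times\R^3\times2^{\mathbb Z}$ with $|P_N\tilde u(t,x)|\ge\ep N$. Its \emph{size} is $\lambda=1/N$. The bubble is \emph{linear} if $|P_Ne^{it\cL}u_0(x)|\ge\ep N/2$. A \emph{predecessor} of $\fb$ is a bubble $(t',x',N')$ with $t'\in I$ and
\begin{equation}\label{pred}
\ep^4\le N'/N\le\ep^{-4},\qquad\ep^4\lambda^2\le t-t'\le\ep^{-4}\lambda^2,\qquad|x-x'|\le\ep^{-4}\lambda .
\end{equation}
\end{definition}

\begin{lemma}[Backward Propagation]\label{back}
Every bubble which is not linear has a predecessor.
\end{lemma}

\begin{proof}
By scaling we may take $N=1$. The kernel of $e^{i\tau\cL}P_1$ at the point $x'$ is $O((1+|\tau|+|x'|)^{-3/2})$. This follows from the dispersive estimate, and from integration by parts when $|x'|\ge8(1+|\tau|)$. For dyadic $R\ge1$ let
\[
\cC_R=(I\cap[t-R,t])\times B(x,R).
\]
Put $u_l=P_{\le1/16}u$ and $\Phi=F(u)-F(u_l)$. Since $P_1F(u_l)=0$ and the bubble is not linear, Duhamel's formula gives
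\begin{equation}\label{duh}
\ep\lesssim\sum_{R\ge1}R^{-3/2}\|\Phi\|_{L^1(\cC_R)} .
\end{equation}
We will use the inequality
\begin{equation}\label{diff}
\|F(f)-F(g)\|_{L^1}\lesssim\|f-g\|_{L^2}\big(\|f\|_{L^4}^2+\|g\|_{L^4}^2\big).
\end{equation}

By \eqref{LP} and \eqref{L4}, $\|\Phi\|_{L^1(\cC_R)}\lesssim E^3R$. Hence the terms with $R>\ep^{-4}$ contribute $O(E^3\ep^2)$ to \eqref{duh}. Let $\Omega_R$ be the part of $\cC_R$ with time coordinate at most $t-\ep^4$. By \eqref{Mo},
\[
\|u-u_l\|_{L^2(\cC_R\setminus\Omega_R)}\lesssim\ep^2ER^{1/2}.
\]
So the sets $\cC_R\setminus\Omega_R$ also contribute $O(E^3\ep^2)$.

Suppose that there is no predecessor, and let $R\le\ep^{-4}$. Then
\begin{equation}\label{nob}
|P_Mu|\le\ep M\quad\text{on }\Omega_R,\qquad\ep^4\le M\le\ep^{-4}.
\end{equation}
Let $w=P_{\le\ep^{-4}}u$. By \eqref{diff}, \eqref{LP} and \eqref{L4},
\[
\|F(u)-F(w)\|_{L^1(\Omega_R)}\lesssim E^3\ep^4R .
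\]
For $M$ as in \eqref{nob}, we combine \eqref{nob} with \eqref{LP} and $|\Omega_R|\lesssim R^4$ to get
\[
\|P_Mu\|_{L^4(\Omega_R)}^2\lesssim\ep ER^{1/2},\qquad
\|P_Mu\|_{L^2(\Omega_R)}\lesssim(\ep MR^2)^{1/4}(ER^{1/2}M^{-1})^{3/4}.
\]
Also $\|P_{\le\ep^4}u\|_{L^4(\Omega_R)}^2\lesssim E^2\ep^8R^2\le\ep ER^{1/2}$. Summing in $M$, we obtain
\[
\|w\|_{L^4(\Omega_R)}^2+\|u_l\|_{L^4(\Omega_R)}^2\lesssim\ep ER^{1/2}\log^2(1/\ep),\qquad
\|w-u_l\|_{L^2(\Omega_R)}\lesssim\ep^{1/4}ER^{7/8}.
\]
By \eqref{diff}, $\|F(w)-F(u_l)\|_{L^1(\Omega_R)}\lesssim E^2\ep^{6/5}R^{11/8}$. Since $\frac{11}8<\frac32$, the inequality \eqref{duh} becomes
\[
\ep\lesssim E^3\ep^2+E^2\ep^{6/5}.
\]
This contradicts \eqref{eps}.
\end{proof}

Next we show that a bubble is detected by the estimates of Section 3. The quantity $\cB$ alone does not see a solution whose modulus is constant along a long null tube. Such a tube has large kinetic energy, which explains the second term in \eqref{cost}.

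\begin{lemma}\label{single}
Let $(t,x,N)$ be a bubble of size $\lambda$ with $t\in I$. Let $t'\in I$ and $|t-t'|\le\ep^4\lambda^2$. Then
\begin{equation}\label{bmass}
\|u(t')\|_{L^2(B(x,2\lambda/\ep))}^2\gtrsim\ep^2\lambda .
\end{equation}
Moreover, for every ball $B\supset B(x,4\ep^{-18}\lambda)$,
\begin{equation}\label{cost}
\frac{\ep^4}\lambda\lesssim\ep^{-3}\cB_B(t')+\ep^{13}\int_B|\nabla u(t')|^2\,dx .
\end{equation}
\end{lemma}

\begin{proof}
The kernel of $P_N$ has $L^2$ norm $O(N^{3/2})$ and decays rapidly at scale $\lambda$. By \eqref{Mo},
\[
\ep N\le|P_Nu(t,x)|\lesssim N^{3/2}\|u(t)\|_{L^2(B(x,\lambda/\ep))}+E\ep^2N .
\]
This and \eqref{B}, with $R=\lambda/\ep$, give \eqref{bmass}.

Let $r=2\lambda/\ep$ and $w(x')=r|u(t',x+rx')|$. Then $\int_{B(0,1)}w^2\gtrsim\ep^3$, and $w$ satisfies \eqref{Mo}. Put $L=\ep^{-17}$ and $K=\ep^{-2}$, and consider the tubes
\[
\mathcal T_a=\{|\sigma|\le a,\ |z|\le a,\ |y|\le L\}\subset B(0,2L),\qquad a\in\{1,K\}.
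\]
On each segment $|y|\le L$ we have $\sup w^2\le\frac1{2L}\int w^2dy+2\int w|w_y|\,dy$. We integrate over $|\sigma|,|z|\le1$ and apply the Cauchy--Schwarz inequality, first in $(y,z)$ and then in $\sigma$. Since $B\supset B(x,2Lr)$, this gives
\[
\ep^3\lesssim\frac1L\int_{\mathcal T_1}w^2+\big(r\,\cB_B(t')\big)^{1/2}.
\]
For fixed $y$, apply Poincar\'e's inequality on the square $|\sigma|,|z|\le K$. Integrating in $y$ and using \eqref{Mo}, we find
\[
\frac1L\int_{\mathcal T_1}w^2\lesssim\frac1{K^2L}\int_{\mathcal T_K}w^2+\frac{K^2}L\int_{\mathcal T_K}|\nabla w|^2\lesssim E^2\ep^4+\ep^{13}\,r\int_B|\nabla u(t')|^2 .
\]
The term $E^2\ep^4$ is absorbed by $\ep^3$. Finally, use $(r\cB_B)^{1/2}\le\theta\ep^3+\theta^{-1}\ep^{-3}r\cB_B$ with a small absolute constant $\theta$, and divide by $r$.
\end{proof}

\section{Chains of Bubbles}

We keep the assumption \eqref{H} until Theorem \ref{key}.

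\begin{definition}
A \emph{chain} is a finite sequence of bubbles $\fb_j=(t_j,x_j,N_j)$, $0\le j\le k$, with $t_j\in I$, in which $\fb_{j+1}$ is a predecessor of $\fb_j$ for $j<k$. Its \emph{length} is $\ell=\sum_{j=0}^k\lambda_j$, where $\lambda_j=1/N_j$.
\end{definition}

By \eqref{pred}, any two bubbles of a chain satisfy
\begin{equation}\label{geo}
|x_i-x_j|\le\ep^{-4}\ell,\qquad|t_i-t_j|\le\ep^{-4}\ell^2 .
\end{equation}

\begin{lemma}\label{chainmass}
Let $\fb_j$ belong to a chain of length $\ell$, and let $t_*\in I$ satisfy $|t_*-t_j|\le\ell^2$. Then
\[
\|u(t_*)\|_{L^2(B(x_j,2\ep^{-30}\ell))}^2\ge\tfrac14\ep^{20}\ell .
\]
\end{lemma}

\begin{proof}
Let $R=2\ep^{-4}\ell$. We first claim that there is $t'\in I$ with
\begin{equation}\label{claim}
|t'-t_j|\le2R^2,\qquad\|u(t')\|_{L^2(B(x_j,2R))}^2\ge\ep^{20}\ell .
\end{equation}

\emph{Case 1: $\lambda_i>\ep^{17}\ell$ for some $i$.} Take $t'=t_i$ and use \eqref{bmass} and \eqref{geo}.

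\emph{Case 2: $\lambda_i\le\ep^{17}\ell$ for all $i$.} Then $B=B(x_j,R)$ contains each of the balls $B(x_i,4\ep^{-18}\lambda_i)$, and $\sum_{i<k}\lambda_i\ge\ell/2$. The intervals $[t_i-\ep^4\lambda_i^2,t_i]$, $i<k$, have disjoint interiors and lie in $J=[t_k,t_0]$, where $|J|\le R^2$. Integrate \eqref{cost} over each of them and add. Theorems \ref{smoothing} and \ref{moraw} give
\[
\ep^8\ell\lesssim\ep^{-3}\int_J\cB_B\,dt+\ep^{13}\int_J\int_B|\nabla u|^2\lesssim\ep^{-3}E^4m+E^2\ep^9\ell,
\]
with $m$ as in Theorem \ref{moraw}. Hence $m\ge\ep^{12}\ell$, and \eqref{claim} follows.

Now apply \eqref{B} between $t'$ and $t_*$, with center $x_j$ and radius $\ep^{-30}\ell$. Since $|t'-t_*|\lesssim\ep^{-8}\ell^2$, the localized $L^2$ norm changes by $O(E\ep^{11}\ell^{1/2})$. This is less than $\frac12\ep^{10}\ell^{1/2}$.
\end{proof}

\begin{corollary}\label{short}
Let $\fb_j$ be the first or the last bubble of a chain of length $\ell$. If $t_*\in I$ and $\|u(t_*)\|_{\Hh}<E$, then
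\[
\ell\le\exp(\ep^{-55})\big(\lambda_j+|t_*-t_j|^{1/2}\big).
\]
\end{corollary}

\begin{proof}
Let $\ell_0=\lambda_j+|t_*-t_j|^{1/2}$, and suppose $\ell>\ell_0$. Starting from $\fb_j$, add the bubbles of the chain one at a time. By \eqref{pred}, each step multiplies the length by at most $2\ep^{-4}$. So for each $a\in[\ell_0,\ell]$, some subchain containing $\fb_j$ has length in $[a,2\ep^{-4}a]$. Lemma \ref{chainmass} applies to this subchain. With $r=4\ep^{-34}a$, it gives
\[
\|u(t_*)\|_{L^2(B(x_j,r))}^2\ge\tfrac1{16}\ep^{54}r .
\]
By \eqref{hardy}, $\ep^{54}\log(\ell/\ell_0)\lesssim E^2$, and the claim follows.
\end{proof}

We can now compare every concentration of the solution with a concentration of the free wave. Smoothness is no longer assumed.

\begin{theorem}\label{key}
Let $u$ be a solution on $I=[0,T]$ with $\|u(0)\|_{\Hh}<E$ and $\|u(T)\|_{\Hh}<E$. Define $\tilde u$ as in Section 5, and let $\Gamma=\exp(\ep^{-56})$. Suppose that $t\ge0$ and $|P_N\tilde u(t,x)|\ge2\ep N$. Then there are $t^\circ\in[0,t]$ and $N^\circ\in2^{\mathbb Z}$ with
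\begin{equation}\label{seed}
\|P_{N^\circ}e^{it^\circ\cL}u_0\|_{L^\infty}\ge\ep N^\circ/4,
\end{equation}
such that the following hold for $\lambda=1/N$ and $\lambda^\circ=1/N^\circ$.

\noindent (1) $t^{1/2}\le\Gamma\big(\lambda^\circ+(t^\circ)^{1/2}\big)$.

\noindent (2) If $\|u(\min(t,T))\|_{\Hh}<E$, and in particular if $t\ge T$, then $\lambda^\circ\le\Gamma\lambda$.

\noindent (3) If $\sup_I\|u\|_{\Hh}<E$, then $(t-t^\circ)^{1/2}\le\Gamma\lambda^\circ$.
\end{theorem}

\begin{proof}
By Theorem \ref{lwp} and \eqref{bern}, we can replace $u$ by a nearby smooth solution. We choose it so close that the strict inequalities in the hypotheses persist, that $(t,x,N)$ is one of its bubbles, and that each of its linear bubbles satisfies \eqref{seed} for the original data.

If $(t,x,N)$ is linear, take $(t^\circ,N^\circ)=(t,N)$. Otherwise let $\fb_0$ be a predecessor, and apply Lemma \ref{back} repeatedly. Since $u$ is bounded on $I\times\R^3$, the sizes of the bubbles with time in $I$ are bounded below. Each step therefore decreases the time by at least a fixed amount. So we obtain a chain $\fb_0,\dots,\fb_k$ with $\fb_k$ linear. Let $\ell$ be its length, and set $(t^\circ,N^\circ)=(t_k,N_k)$. By \eqref{pred} we have $\lambda\le\ep^{-4}\ell$, and with \eqref{geo} this gives
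\[
\lambda^\circ+(t-t^\circ)^{1/2}\le\ep^{-7}\ell .
\]
It remains to bound $\ell$ by Corollary \ref{short}. For (1), use $j=k$ and $t_*=0$. For (2), use $j=0$ and $t_*=\min(t,T)$, noting that $\lambda_0+|t_*-t_0|^{1/2}\le2\ep^{-4}\lambda$. For (3), use $j=k$ and $t_*=t_k$.
\end{proof}

\section{Proofs of the Main Theorems}

Note that $\log\Gamma\le CE^{560}$ by \eqref{eps}. Lemma \ref{crit} and Theorem \ref{key} together give the following statement. Suppose that $u$ does not scatter, $0<T<T_+$, and $\|u_0\|_{\Hh},\|u(T)\|_{\Hh}<E$. Then some pair $(t^\circ,N^\circ)$ satisfying \eqref{seed} obeys
\begin{align}
\lambda^\circ&\le\Gamma\ep^{-1}(T_+-T)^{1/2}&&\text{if }T_+<\infty,\label{fin}\\
T^{1/2}&\le\Gamma\big(\lambda^\circ+(t^\circ)^{1/2}\big)&&\text{if }T_+=\infty.\label{inf}
\end{align}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $u$ does not scatter and that $\|u(T_n)\|_{\Hh}$ is bounded along a sequence $T_n\uparrow T_+$. Then one value of $E$, and hence of $\ep$ and $\Gamma$, serves for all $n$.

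By Bernstein's inequality, $\sup_tN^{-1}\|P_Ne^{it\cL}u_0\|_{L^\infty}\lesssim\|P_Nu_0\|_{\Hh}$, which tends to $0$ as $N\to0$ and as $N\to\infty$. For fixed $N$, the dispersive estimate and density show that $\|P_Ne^{it\cL}u_0\|_{L^\infty}\to0$ as $t\to\infty$. So the pairs satisfying \eqref{seed} involve finitely many $N^\circ$ and a bounded set of $t^\circ$. For $T=T_n$ with $n$ large, this contradicts \eqref{fin} or \eqref{inf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
For $0<T<T_+$, take $E=1+\max(\|u_0\|_{\Hh},\|u(T)\|_{\Hh})$.

In case (1), the condition \eqref{seed} and Bernstein's inequality give $\ep\lesssim_s(\lambda^\circ)^{s-1/2}\|u_0\|_{\dot H^s}$. With \eqref{fin}, we obtain
\[
\log\frac1{T_+-T}\le C(u_0,s)E^{560}.
\]
In case (2), the condition \eqref{seed} gives $\ep N^\circ\lesssim\min\big((N^\circ)^3,(t^\circ)^{-3/2}\big)\|u_0\|_{L^1}$. Thus $\lambda^\circ+(t^\circ)^{1/2}\le C(u_0)\ep^{-1/2}$, and \eqref{inf} yields $\log T\le C(u_0)E^{560}$. Both conclusions follow because $\gamma<1/560$.
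\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
We may assume $I=[0,T]$. By Bernstein's inequality and the $L^4_tL^3_x$ Strichartz estimate,
\begin{equation}\label{count}
\sum_NN^{-2}\int_\R\|P_Ne^{it\cL}u_0\|_{L^\infty}^4\,dt\lesssim\sum_N\|P_Nu_0\|_{\Hh}^4\lesssim E^4 .
\end{equation}
We have $\|\partial_tP_Ne^{it\cL}u_0\|_{L^\infty}\lesssim EN^3$. So if $(t^\circ,N^\circ)$ satisfies \eqref{seed}, the times $|t-t^\circ|\le\ep^2(N^\circ)^{-2}$ contribute $\gtrsim\ep^6$ to the term $N=N^\circ$ in \eqref{count}. Choose a maximal family of pairs $(t_i,N_i)$ satisfying \eqref{seed}, subject to $|t_i-t_j|\ge N_i^{-2}$ whenever $i\ne j$ and $N_i=N_j$. It has at most $\ep^{-7}$ members.

Let $\mathcal I_N=\{t\in I:\|P_Nu(t)\|_{L^\infty}>2\ep N\}$. If $t\in\mathcal I_N$, then parts (2) and (3) of Theorem \ref{key} and maximality give an index $i$ with
\[
N\le\Gamma N_i,\qquad|t-t_i|\le2\Gamma^2N_i^{-2}.
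\]
By \eqref{bern}, the function $b=\sum_N1_{\mathcal I_N}P_Nu$ satisfies
\[
\|b\|_{S(I)}\le C\sum_i\sum_{N\le\Gamma N_i}EN^{2/5}(\Gamma^2N_i^{-2})^{1/5}\le C'\ep^{-7}E\,\Gamma^{4/5}\le\Gamma .
\]

Let $\eta>0$ be an absolute constant so small that, by \eqref{str}, $\|u\|_{S(J)}\le\eta$ implies $\|u\|_{W(J)}\lesssim E$. If $J\subset I$ and $\|u\|_{S(J)}=\eta$, then \eqref{ref} gives
\[
\|u-b\|_{S(J)}\le C\ep^{1/3}E^{2/3}\le\eta/2,
\]
and so $\|b\|_{S(J)}\ge\eta/2$. Divide $I$ into such intervals and one remaining interval on which the norm is at most $\eta$. We conclude that $\|u\|_{S(I)}^5\le(2\Gamma)^5+\eta^5$.
\end{proof}

\section{Other Dimensions and Powers}

When the solution has finite mass and is bounded above the critical regularity, no localization is needed. The null plane identities then apply in every dimension.

\begin{theorem}
Consider \eqref{gen} with $\mu=\pm1$ and an even integer $\alpha>4/d$, and let $s>s_c=\frac d2-\frac2\alpha$. If a maximal $H^s$ solution satisfies $\sup_{[0,T_+)}\|u(t)\|_{H^s}<\infty$, then $T_+=\infty$ and $u$ scatters in $H^s$.
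\end{theorem}

\begin{proof}
Constants may now depend on $d$, $\alpha$ and $s$. Let $E\ge1$ bound the $H^s$ norm, and note that $s_c\ge\frac12$. The subcritical local theory \cite{CW,GS1} gives $T_+=\infty$.

After a rotation, the operator in \eqref{gen} is $2\partial_\sigma\partial_y$ plus an operator in the remaining variables $z\in\R^{d-2}$. For smooth solutions, the computation leading to \eqref{action} applies with $\phi=1$ and $f_1=f_2=0$, because the nonlinear term in \eqref{law2} is still a derivative in $y$. By \eqref{mom}, $|\mathcal A|\le E^4$. Using \eqref{pos} and $\sup_y|u|^2\le\int|u|\,|\partial_y|u||\,dy$, we find $\|u\|_{L^4_{t,\sigma}L^2_zL^\infty_y}\lesssim E$. H\"older's inequality then gives
\begin{equation}\label{L4inf}
\|P_{\le N}u\|_{L^4_tL^\infty_x([0,\infty)\times\R^d)}\lesssim N^{d/2}E,\qquad N\ge1 .
\end{equation}
This extends to $H^s$ solutions by approximation on compact time intervals.

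Let $p=\alpha(d+2)/2$ and $p_0=2(d+2)/d<p$. Suppose $\|u\|_{L^p(J\times\R^d)}=\eta$, with $\eta$ a small constant. Then the Strichartz norms of $\langle\nabla\rangle^su$ on $J$ are $O(E)$. By Sobolev embedding, $\|P_{>N}u\|_{L^p(J\times\R^d)}\lesssim N^{s_c-s}E$, where $P_{>N}=1-P_{\le N}$. Fix $N=N(E)$ so that this norm is at most $\eta/4$.

Let $\mathcal I=\{t:\|P_{\le N}u(t)\|_{L^\infty}>\delta\}$. Then
\[
\|P_{\le N}u\|_{L^p((J\setminus\mathcal I)\times\R^d)}\le\delta^{1-p_0/p}(CE)^{p_0/p}\le\eta/4
\]
for a suitable $\delta=\delta(E)$. So $P_{\le N}u$ has $L^p$ norm at least $\eta/2$ on $(J\cap\mathcal I)\times\R^d$. Since $\|P_{\le N}u(t)\|_{L^p}\lesssim N^{d/2}E$, it follows that $|J\cap\mathcal I|\ge c(E)>0$.

By \eqref{L4inf}, $\mathcal I$ has finite measure. Hence there are only finitely many disjoint such intervals $J$, and $u\in L^p([0,\infty)\times\R^d)$. The Strichartz norms of $\langle\nabla\rangle^su$ are then finite on $[0,\infty)$, and the Duhamel integral converges in $H^s$.
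\end{proof}

\end{document}
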